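\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\calclayout
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\DeclareMathOperator{\cvg}{cvg}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hf}{hf}
\DeclareMathOperator{\Bs}{Bs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\title[Exact covering gonalities in positive characteristic]{Exact covering gonalities of complete intersections in positive characteristic}
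\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that in every positive characteristic, with inseparable covering families allowed, a very general hypersurface of dimension $n$ and degree $d\geq 2n+2$ has covering gonality $d-\lfloor(\sqrt{16n+1}-1)/2\rfloor$. We also show that a very general complete intersection of large multidegree $(d_1,\ldots,d_r)$ has covering gonality $d_1\cdots d_r-\gamma$, with $\gamma$ independent of the degrees. We compute $\gamma$ in codimension two and in dimension at most two.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{gonality} of an irreducible curve is the least degree of a nonconstant map from its normalization to $\PP^1$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU} used it to measure how far a complex variety is from being uniruled, and Smith \cite{Smi} extended their invariant to all fields.

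\begin{definition}
The \emph{covering gonality} $\cvg(X)$ of an irreducible proper variety $X$ is the least degree of a finite surjection $\mathcal C\to\PP^1\times B$ of irreducible varieties for which $\mathcal C$ admits a dominant generically finite map to $X$.
\end{definition}

The map $\mathcal C\to X$ may be inseparable. Lower bounds over $\CC$ are obtained by pulling back canonical forms, and an inseparable map kills them. Indeed, there are unirational smooth surfaces of arbitrarily large degree in $\PP^3$ \cite{SK}. Using Chow groups in place of forms, Smith proved the following, which is the best published bound that we know in positive characteristic.

\begin{theorem}[\cite{Smi}, Theorem 1.4]\label{smith}
Over an uncountable field, a very general complete intersection $X\subset\PP^N$ of multidegree $(d_1,\ldots,d_r)$ satisfies $\cvg(X)\geq\frac12(\sum_i d_i-N+2)$.
\end{theorem}

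Much more is known over $\CC$. Put
\[
h_n=\left\lfloor\frac{\sqrt{16n+1}-1}{2}\right\rfloor=\max\{h: h(h+1)\leq 4n\}.
\]
Bastianelli, Ciliberto, Flamini and Supino \cite[Theorem 1.1]{BCFS} showed that a very general complex hypersurface of dimension $n$ and degree $d\geq 2n+2$ satisfies
\begin{equation}\label{bcfs}
d-\left\lfloor\frac{\sqrt{16n+9}-1}{2}\right\rfloor\leq\cvg(X)\leq d-h_n.
\end{equation}
The two sides differ for infinitely many $n$. For general complex complete intersections of large multidegree, Chen, Church and Zhao \cite[Theorem B]{CCZ} proved $\cvg(X)\geq(1-\epsilon)d_1\cdots d_r$. For complete intersection curves, Hotchkiss, Lau and Ullery \cite{HLU} computed the gonality by multisecant planes, under conditions on the degrees.

We replace Theorem \ref{smith} by equalities. Throughout, $k$ is an uncountable field of characteristic $p>0$.

\begin{theorem}\label{hyp}
A very general hypersurface $X\subset\PP^{n+1}_k$ of degree $d\geq 2n+2$ has
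\[
\cvg(X)=d-\left\lfloor\frac{\sqrt{16n+1}-1}{2}\right\rfloor .
\]
\end{theorem}

\begin{theorem}\label{ci}
Let $n\geq1$, $r\geq2$ and $N=n+r$. There is a number $d_0$, depending only on $N$, such that a very general complete intersection $X\subset\PP^N_k$ of degrees $d_1,\ldots,d_r\geq d_0$ has the following properties.
\begin{enumerate}
\item Every curve on $X$ has gonality at least $d_1\cdots d_r-N^{3r}$.
\item $\cvg(X)\leq d_1\cdots d_r-r(n+1)$, with equality if $r=2$ or $n\leq2$.
\item There is an integer $\gamma(n,r,p)$ such that $\cvg(X)=d_1\cdots d_r-\gamma(n,r,p)$ once all the $d_i$ are large in terms of $n,r,p$.
\end{enumerate}
\end{theorem}

For instance, in codimension two the covering gonality is $d_1d_2-2n-2$ for large $d_1,d_2$. Along the way we get $\cvg(X)\geq\sum_i d_i-N+1$ for every multidegree (Corollary \ref{additive}). The proofs also work in characteristic zero. They do not determine $\cvg(X)$ for hypersurfaces with $n+2\leq d\leq 2n+1$, nor the value of $\gamma(n,r,p)$ when $n,r\geq3$.

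The main new tool is Theorem \ref{cb}, a Cayley--Bacharach theorem for rational equivalences of zero-cycles. It is proved with Milnor symbols and valuations, so inseparability does not affect it. We combine it with the method of linear sections of Riedl and Yang \cite{RY}, and with Smith's idea of placing unwanted points on an auxiliary divisor. The outline of the proof of Theorem \ref{hyp} is that of \cite{BCFS}, but each step needs a different argument.

Section \ref{formal} sets up the language of generic points, and Section \ref{cbsec} proves the Cayley--Bacharach theorem. Theorems \ref{hyp} and \ref{ci} are proved in Sections \ref{hypsec} and \ref{cisec}. The proofs of three auxiliary lemmas are postponed to Section \ref{aux}.

\section{Formal properties of generic points and pencils}\label{formal}
By \cite[Proposition 2.4(2)]{Smi} we may take $k$ algebraically closed. All points are $k$-points. We write $\FF=\overline{\FF}_p$. The letters $K,L$ denote algebraically closed subfields of $k$ of finite transcendence degree over $\FF$.

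\begin{definition}
Let $\xi$ be a point of an irreducible $K$-variety $T$. Its \emph{locus} over $K$ is the smallest closed $K$-subvariety containing it. Its \emph{defect} over $K$ is the codimension of the locus, that is, $\dim T-\trdeg_KK(\xi)$. The point is \emph{generic} over $K$ if its defect is zero.
\end{definition}

When no field is named we mean $\FF$, and a field that is not algebraically closed is replaced by its algebraic closure. Points with the same locus are conjugate under $\Aut(k/K)$. The defect does not increase under flat maps. It increases by at most $a$ when $K$ is replaced by an extension of transcendence degree $a$.

Fix $N$ and $1\leq d_1\leq\cdots\leq d_r$, and put
\[
n=N-r,\qquad m=\sum_id_i-N-1,\qquad V=\bigoplus_iH^0(\PP^N,\OO(d_i)).
\]
Let $X_F$ be the zero scheme of $F\in V$. The variety $\XX=\{(F,x):x\in X_F\}$ is irreducible of dimension $\dim V+n$, and defects of pairs $(F,x)$ are measured in $\XX$. We prove our theorems for all generic $F$. For such $F$,
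\begin{quote}
$\cvg(X_F)$ is the least gonality of an irreducible curve on $X_F$ containing a point $x$ with $(F,x)$ generic.
\end{quote}
This follows from \cite[Proposition 2.4(5)]{Smi}, because all such $x$ are conjugate over $\FF(F)$. We use freely that the image of a curve under a nonconstant map has no larger gonality \cite[Proposition A.1]{Poo}.

A \emph{relation} on $X_F$ is a zero-cycle $z$ that vanishes in $\mathrm{CH}_0(X_F)\otimes\QQ$. Its support is written $|z|$. Relations remain relations under specialization \cite[\S20.3]{Ful}.

The following notation is used whenever $C\subset X_F$ is an irreducible curve of gonality $e$. Let $\pi$ be a map of degree $e$ from its normalization to $\PP^1$. By minimality $\pi$ is not a $p$-th power, so it is separable. Choose a field $L$ over which $F,C,\pi$ are defined, and $t,t'\in k$ algebraically independent over $L$. Let $Z_t,Z_{t'}\subset C$ be the images of the fibers over $t,t'$. Fix an automorphism of $k/L$ exchanging $t$ and $t'$. It carries an object with subscript $t$ to the object denoted with subscript $t'$.

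\begin{lemma}\label{pencil}
\begin{enumerate}
\item $Z_t$ consists of $e$ distinct points and is an orbit of $\Aut(k/L(t))$. The automorphisms of $k/L$ preserving $Z_t\cup Z_{t'}$ act transitively on it.
\item A closed set defined over $\overline{L(t)}$ that meets $Z_{t'}$ contains $C$.
\item If $x\in Z_t$ and $x_0\in C$, the defect of $(F,x)$ is at most that of $(F,x_0)$.
\item Let $q\in X_F$ be algebraic over $L(t)$ but not defined over $L$, and let $O_t$ be its orbit under $\Aut(k/L(t))$. Then $O_t\cap O_{t'}=\emptyset$, and $O_t-O_{t'}$ is a relation. In particular $Z_t-Z_{t'}$ is a relation.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $Z_t$ is the geometric generic fiber of $\pi$, both over $L$ and over $\overline{L(t')}$, and symmetrically for $Z_{t'}$. This gives (1)--(3). In (4), the locus of $(q,t)$ over $L$ is a curve in $X_F\times\PP^1$. Its fibers over $t$ and $t'$ are $aO_t$ and $aO_{t'}$, where $a$ is its inseparable degree over $\PP^1$. The orbits are disjoint because $\overline{L(t)}\cap\overline{L(t')}=L$.
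\end{proof}

\begin{lemma}\label{push}
If each of $q_1,\ldots,q_s\in\PP^N$ has transcendence degree at least $s$ over $K$, there are hyperplanes $H_j\ni q_j$ with $(H_1,\ldots,H_s)$ generic over $K$.
\end{lemma}
\begin{proof}
Choose $H_j$ generic among hyperplanes through $q_j$, over the field generated by $K$, all the $q_i$ and the earlier $H_i$. The field $K(H_1,\ldots,H_{j-1})$ has transcendence degree at most $(j-1)N$ over $K$, while these hyperplanes have transcendence degree at least $(j-1)(N-1)$ over $K(q_j)$. So the locus of $q_j$ over that field has dimension at least $s-j+1>0$. It meets every hyperplane, so $H_j$ is generic over that field.
\end{proof}

\section{A Cayley--Bacharach theorem for relations}\label{cbsec}

\begin{theorem}\label{cb}
Let $(F,x)\in\XX$ have defect at most $c$, and let $(H_1,\ldots,H_s)$ be a possibly empty tuple of hyperplanes that is generic over $\FF(F,x)$. Let $G=G_1\cdots G_r$ be a product of forms with
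\[
\deg G_i\leq d_i,\qquad \deg G\leq m-c,\qquad G(x)\neq0.
\]
If $z$ is a relation on $X_F$ supported on $\{x\}\cup\{G=0\}\cup H_1\cup\cdots\cup H_s$, then $x\notin|z|$.
\end{theorem}

Note that any product of at most $m-c$ linear forms can be grouped into factors $G_i$ of the required degrees.

The obstruction comes from the following lemma. Call $y\in\PP^N$ \emph{free} over $K$ if it is a generic point, over $K$, of the smallest coordinate subspace containing it.

\begin{lemma}\label{recip}
Let $X\subset\PP^N_k$ be closed, and suppose that no point of $X$ on a coordinate hyperplane is free over $K$. Then no relation on $X$ has exactly one free point in its support.
\end{lemma}
\begin{proof}
Suppose $x$ is the only free point of $|z|$, and put $u_i=y_i/y_0$. The elements $u_i(x)$ are algebraically independent over $K$. So there is a valuation $v:k^*\to\Gamma$, trivial on $K$, whose values on them are linearly independent in the $\QQ$-vector space $\Gamma$. Since $v(a)\wedge v(1-a)=0$, there is a homomorphism on Milnor $K$-theory
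\[
\phi:K^M_N(k)\to\textstyle\bigwedge^N\Gamma,\qquad\{a_1,\ldots,a_N\}\mapsto v(a_1)\wedge\cdots\wedge v(a_N).
\]
It kills any symbol whose entries are algebraically dependent over $K$. Put $\Phi(y)=\phi\{u_1(y),\ldots,u_N(y)\}$ for $y$ in the torus, and $\Phi(y)=0$ otherwise. Then $\Phi(x)\neq0$, and $\Phi$ vanishes at points that are not free. It therefore suffices to show that $\Phi$ kills $\nu_*\mathrm{div}(g)$ whenever $\nu:C\to X$ is a map from a smooth projective curve and $g\in k(C)^*$.

This is clear if $\nu(C)$ lies in a coordinate hyperplane. Otherwise, Suslin's reciprocity law \cite[Proposition 7.4.4]{GS} says that the tame symbols satisfy
\[
\sum_{b\in C}\partial_b\{g,u_1,\ldots,u_N\}=0\quad\text{in }K_N^M(k).
\]
If $\nu(b)$ is in the torus, $\phi$ takes the term at $b$ to $\mathrm{ord}_b(g)\Phi(\nu(b))$.

It remains to see that $\phi$ kills the other terms. Permuting the homogeneous coordinates changes the symbol only by a sign and $2$-torsion. So suppose that the coordinates not vanishing at $\nu(b)$ are $y_0,\ldots,y_j$, with $j<N$. Then $u_1,\ldots,u_j$ are units at $b$, and the term at $b$ is a multiple of $\{u_1(b),\ldots,u_j(b)\}$ in the ring $K^M_*(k)$. These entries are algebraically dependent over $K$, because $\nu(b)$ is not free. So $\phi$ kills the term.
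\end{proof}

To remove the defect we pass to a larger projective space. Given a list of positive degrees, let $P_N$ be the space of tuples of polynomials on $k^N$ that vanish at $0$ and have at most these degrees. For a $\GL_N$-stable closed subvariety $B\subset P_N$, let $B^{(j)}\subset P_{N+j}$ consist of the tuples whose restriction to some $N$-dimensional linear subspace lies in $B$.

\begin{lemma}\label{ext}
Let $B\subset P_N$ be closed, irreducible and $\GL_N$-stable.
\begin{enumerate}
\item If $\codim B\leq c$, then $B^{(c)}=P_{N+c}$.
\item Suppose $\codim B=c\geq2$ and $\codim B^{(1)}\geq c-1$. Then there is a closed $\GL_1$-stable set $B_1\subset P_1$ of codimension $c+N-1$, defined over any algebraically closed field of definition of $B$, such that every $f\in B$ restricts to an element of $B_1$ on some line through $0$.
\end{enumerate}
\end{lemma}

Part (1) is a form of the technique of \cite{RY}. Part (2) is a version of the classification of $1$-clustered families by Coskun and Riedl \cite{CR}. Section \ref{aux} gives proofs valid in any characteristic.

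\begin{proof}[Proof of Theorem \ref{cb}]
First let $c=0$. Then $(F,x)$ is generic over $K=\overline{\FF(H_1,\ldots,H_s)}$. After multiplying the $G_i$ by linear forms not vanishing at $x$, we may assume $\deg G=m$. Factor $y_0\cdots y_N=A_1\cdots A_r$ into monomials with $\deg A_i=d_i-\deg G_i$. Take $\epsilon_1,\ldots,\epsilon_r$ algebraically independent over $K(F,x,G_1,\ldots,G_r)$, and put
\[
F_i^0=F_i+\epsilon_iA_iG_i .
\]

We claim that $(F^0,x)$ is a generic point of $V\times\Aff^N$ over $K$. Use coordinates $(a,\sigma)$ on $V\times\Aff^N$, where $a$ lists the nonconstant coefficients of the affine equations together with the coordinates of the point, and $\sigma_i$ is the value of the $i$-th equation at the point. Thus $\XX$ is given by $\sigma=0$, and the entries of $a(F,x)$ are algebraically independent over $K$. Let $Q=\sum_\alpha Q_\alpha(a)\sigma^\alpha$ be a nonzero polynomial over $K$, of order $j$ in $\sigma$. As a polynomial in $\epsilon$, the value $Q(F^0,x)$ has degree $j$ part
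\[
\sum_{|\alpha|=j}Q_\alpha(a(F,x))\prod_i\bigl(\epsilon_iA_i(x)G_i(x)\bigr)^{\alpha_i}\neq0 .
\]
This proves the claim.

So $x$ is free over $K_0=\overline{K(F^0)}$. No $F_i^0$ vanishes identically on a coordinate subspace, so a zero of some $F_i^0$ is not free over $K_0$. This applies to every point of $X_F$ on a coordinate hyperplane or on $\{G=0\}$. The points of $H_j$ are not free either. Lemma \ref{recip} now gives $x\notin|z|$.

For general $c$, choose a standard affine chart containing $x$. Write $f(y)=F(x+y)$ and $H_j=\{x+y:l_j(y)=1\}$ with $l_j$ linear. The tuple $(f,l)$ has defect at most $c$ in the space $P_N$ for the degrees $(d_1,\ldots,d_r,1,\ldots,1)$. After a generic linear change of the coordinates $y$, its locus $B$ is $\GL_N$-stable of codimension at most $c$.

The pairs $(g,\iota)$, where $g\in P_{N+c}$ and $\iota:k^N\to k^{N+c}$ is a linear injection with $g\circ\iota\in B$, form an irreducible variety. It surjects onto $B$, and onto $P_{N+c}$ by Lemma \ref{ext}(1). Hence $(f,l)=g\circ\iota$ for a generic $g$. Moving the origin to a generic point $x'$ turns $g$ into a generic tuple $(F',x',H'_1,\ldots,H'_s)$ in $\PP^{N+c}$. We obtain a linear embedding $\PP^N\to\PP^{N+c}$ taking $x$ to $x'$, $X_F$ into $X_{F'}$ and $H_j$ into $H_j'$. Extend the $G_i$ to $\PP^{N+c}$ and apply the first case, in which $m$ has become $m-c$.
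\end{proof}

\begin{corollary}\label{additive}
Let $(F,x)$ have defect at most $c$, where $c\leq m$.
\begin{enumerate}
\item The support of a relation involving $x$ has at least $m-c+2$ points.
\item An irreducible curve on $X_F$ through $x$ has gonality at least $m-c+2$.
\end{enumerate}
In particular $\cvg(X_F)\geq\sum_id_i-N+1$ for generic $F$.
\end{corollary}
\begin{proof}
If (1) fails, a product of linear forms, one for each other point of the support, contradicts Theorem \ref{cb}.

For (2), write $Z_t=\{x_1,\ldots,x_e\}$ and $Z_{t'}=\{y_1,\ldots,y_e\}$. The pair $(F,x_1)$ has defect at most $c$. By Lemma \ref{push}, $y_1$ lies on a hyperplane generic over $\FF(F,x_1)$. If $2\leq j\leq e$, then the curve is not a line, so $y_j$ is off the line $\overline{x_1x_j}$ by Lemma \ref{pencil}(2). Hence some linear form vanishes at $x_j$ and $y_j$ but not at $x_1$. Apply Theorem \ref{cb} to $Z_t-Z_{t'}$ and the product of these $e-1$ forms. It gives $e-1>m-c$.
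\end{proof}

\section{Covering gonalities of hypersurfaces}\label{hypsec}
Let $r=1$, $d\geq2n+2$ and $X=X_F$ with $F$ generic. Thus $m=d-n-2\geq n$. We need a classical estimate for points in the plane (compare \cite{EP}), proved in Section \ref{aux}.

\begin{lemma}\label{plane}
Let $\Gamma\subset\PP^2$ be a minimal set failing to impose independent conditions on forms of degree $m$, and let $\delta$ be the least degree of a curve containing it. Then
\[
\#\Gamma\geq\sum_{i=0}^{m+1}\min(i+1,\delta,m+2-i).
\]
For $m\geq4$ the sum is $2m+2$ if $\delta=2$, is $3m$ if $\delta=3$, and is at least $4m-4$ if $\delta\geq4$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{hyp}]
\emph{The upper bound.} We specialize \eqref{bcfs}; compare \cite{CS}. A generic pair $(F,x)$ is given by algebraically independent coordinates $a$, as in the proof of Theorem \ref{cb}. Extend the $p$-adic Gauss valuation of $\QQ(a)$ to its algebraic closure $\Omega$. By \eqref{bcfs}, the generic pointed hypersurface over $\Omega$ contains a curve $\widetilde C$ through the marked point with a function $\pi$ of degree at most $d-h_n$.

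Let $C$ be a component through $x$ of the flat limit of $\widetilde C$. Extend the valuation to one of $\Omega(\widetilde C)$ centered at the generic point of $C$. Its restriction to $\Omega(\pi)$ has transcendental residue extension. Since $\Omega$ is algebraically closed, this restriction is a Gauss valuation in a suitable coordinate, and its residue field is rational. The residue field of $\Omega(\widetilde C)$ has degree at most $d-h_n$ over it, and contains the function field of $C$. So $\cvg(X)\leq d-h_n$.

\smallskip
For the lower bound, suppose that a curve $C$ through a generic point has gonality $e<d-h_n$. With Corollary \ref{additive}, this gives
\begin{equation}\label{range}
m+2\leq e\leq m+n+1-h_n .
\end{equation}
As $h_n=n$ for $n\leq3$, we have $m\geq n\geq4$ and $h_n\geq3$. In particular $e\leq2m-2$. Fix $x\in Z_t$; the pair $(F,x)$ is generic.

\smallskip
\emph{Step 1: $Z_t$ lies on a line.} Suppose not. A general projection defined over $L$ maps $C$ birationally to a plane curve $\overline C$ and keeps $Z_t$ noncollinear. We identify the fibers with their images. Since $\deg\overline C\geq e>3$, no curve of degree at most $3$ defined over $\overline{L(t)}$ meets $Z_{t'}$, and symmetrically. In particular, a line through two points of one fiber misses the other.

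A line containing $m$ points of $Z_t$ would have a distinct conjugate over $L(t)$, giving $e\geq2m-1$. So every line contains at most $m-1$ points of $Z_t\cup Z_{t'}$.

Put one point $y\in Z_{t'}$ on a hyperplane generic over $\FF(F,x)$. By Theorem \ref{cb}, the other $2e-1$ points of $Z_t\cup Z_{t'}$ fail to impose independent conditions on plane forms of degree $m$. Let $\Gamma$ be a minimal subset with this property, and let $E$ be a curve of least degree $\delta$ containing it. As $\#\Gamma\leq4m-5$, Lemma \ref{plane} gives $\delta\leq3$.

If $E=\lambda+E'$ with $\lambda$ a line, then $\Gamma\setminus E'$ is a nonempty set of at most $m-1$ points. So $E'$ and at most $m-2$ lines pass through all but exactly one point of $\Gamma$, contrary to minimality. Thus $E$ is an irreducible conic or cubic. Now $\#\Gamma\geq2m+2>e$, so $\Gamma$ meets both fibers. If $E$ contained more than $\delta^2$ points of one fiber, they would determine it by B\'ezout's theorem, and it would miss the other fiber. Hence $\#\Gamma\leq2\delta^2$.

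This excludes $\delta=2$. For $\delta=3$ it gives $3m\leq18$, so $4\leq n\leq m\leq6$. Since $h_4=3$ and $h_5=h_6=4$, inequality \eqref{range} then gives $2e\leq3m$. This contradicts $3m\leq\#\Gamma\leq2e-1$.

\smallskip
\emph{Step 2: the line $\ell_t$ through $Z_t$ satisfies $\ell_t\cdot X=Z_t+(d-e)o$, with $o$ defined over $L$.} By Corollary \ref{additive}(2), $\ell_t\not\subset X$. Suppose that a point $q\in(\ell_t\cap X)\setminus Z_t$ is not defined over $L$. Its orbit $O_t\subset\ell_t$ has $e'\leq d-e\leq n$ points, and the defect $c$ of $(F,q)$ is at most $n-1$. Also $q\notin\ell_{t'}$, since otherwise $\ell_{t'}$ would contain the locus of $q$ over $L$, which is a curve in $X$.

Any other point $q'\in O_t$ spans $\ell_t$ with $q$, so $x$ is algebraic over $\FF(F,q,q')$. Hence $q'$ has transcendence degree at least $c$ over $\FF(F,q)$. By Lemma \ref{push} we can put $s=\min(c,e'-1)$ of these points on hyperplanes that are jointly generic over $\FF(F,q)$. Take a linear form through each of the remaining $e'-1-s$ points, and one vanishing on $\ell_{t'}$, all nonzero at $q$. Their product has degree
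\[
e'-s=\max(e'-c,1)\leq n-c\leq m-c.
\]
This contradicts Theorem \ref{cb} for the relation $O_t-O_{t'}$.

So the points of $(\ell_t\cap X)\setminus Z_t$ are defined over $L$. There is at most one of them, since $\ell_t$ is not defined over $L$. The points of $Z_t$ occur in $\ell_t\cdot X$ with equal multiplicity, and this is $1$ because $2e\geq2(d-n)>d$.

\smallskip
\emph{Step 3: $h=d-e$ satisfies $h(h+1)=4n+2$.} In a standard affine chart, let $f_1+\cdots+f_d$ be the Taylor expansion of $F$ at $o$. Let $U$ be the space of tuples of forms of degrees $1,\ldots,h-1$ on $\PP^n$, and let $\mathcal Y\subset U\times\PP^n$ be the universal zero scheme. Put $f=(f_1,\ldots,f_{h-1})$, and let $y\in\PP^n$ be the direction of $\ell_t$. Then $(f,y)\in\mathcal Y$.

The triples $(F,o,\ell)$ with $o$ in the chart and contact order at least $h$ form the product of $\mathcal Y$ with an affine space. This product has dimension $\dim V+2n+1-h$. Our triple has transcendence degree at least $\dim V+n$, because $x$ is algebraic over it. So the defect of $(f,y)$ is at most
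\[
c:=n+1-h .
\]

The point $y$ is fixed by $\Aut(k/L(t))$ and is not defined over $L$. By L\"uroth's theorem, its locus $Q$ over $L$ is a rational curve in $\{f=0\}$. Corollary \ref{additive}(2) therefore gives $c\geq\binom h2-n$, that is, $h(h+1)\leq4n+2$. Since $h>h_n$, equality holds. As $n\geq4$, it follows that
\[
h\geq5,\qquad n\geq h+2,\qquad c=\tbinom h2-n\geq3 .
\]

\smallskip
\emph{Step 4: this equality is impossible.} Let $B\subset P_n$ be the locus of the Taylor expansion of $f$ at $y$, taken in a standard chart and in generic linear coordinates. Then $\codim B\leq c$. The generic members of $B$ and of $B^{(1)}$ define projective schemes with a rational curve through the origin. Moving the origin to a generic point and applying Corollary \ref{additive}(2) in $\PP^n$ and $\PP^{n+1}$, we get $\codim B=c$ and $\codim B^{(1)}\geq c-1$.

By Lemma \ref{ext}(2) there is a line $\lambda\ni y$ on which the expansion of $f$ lies in an $\FF$-variety $B_1$ of dimension $\binom h2-(c+n-1)=1$. We may take $\lambda$ defined over $\overline{L(t)}$. Exchanging $t$ and $t'$ gives a second such flag $(y',\lambda')$ for the same $f$. Since $\dim\mathcal Y=\dim U+c$ and $y'$ is transcendental over $\FF(f,y)$,
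\[
\trdeg_\FF\FF(f,y,y')\geq\dim U+1 .
\]

We bound the same number by choosing first the two flags and then $f$. Restriction of $U$ to a line has rank $\binom{h+1}2-1=2n$.
\begin{itemize}
\item If $\lambda$ and $\lambda'$ are disjoint, the flags have $4n-2$ parameters and restriction to $\lambda\cup\lambda'$ has rank $4n$. The bound is $(4n-2)+(\dim U-4n+2)=\dim U$.
\item If they meet in one point, the flags have $3n$ parameters and the rank is $4n-(h-1)$. The bound is $\dim U+h+1-n<\dim U$.
\item If $\lambda=\lambda'$, then $\lambda$ contains $y'$ and hence $Q$, so $f|_\lambda=0$. The bound is $2n+(\dim U-2n)=\dim U$.
\end{itemize}
Each case is a contradiction.
\end{proof}

\section{Covering gonalities of complete intersections}\label{cisec}
Put $D=d_1\cdots d_r$. Theorem \ref{ci} will follow from a description of the pencils of low degree.

\begin{theorem}\label{structure}
Let $F$ be generic and $d_1$ large in terms of $N$. Let $C\subset X=X_F$ be an irreducible curve of gonality $e\leq D$. Then $D-e$ is bounded in terms of $N$, and there is an $r$-plane $\Lambda_t$, stable under $\Aut(k/L(t))$ and meeting $X$ properly, such that
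\[
\Lambda_t\cdot X=Z_t+R
\]
with $R$ an effective cycle defined over $L$.
\end{theorem}

We first place $Z_t$ on an $r$-dimensional variety $W$ of bounded degree, and then show that it fills almost all of $W\cap X$.

The first step uses Hilbert functions, in the spirit of \cite{CP}. For a finite set $Z\subset\PP^N$, let $\hf_Z(a)$ be the number of conditions it imposes on forms of degree $a$. Let $\Bs_Z(a)$ be the common zero set of the forms of degree $a$ vanishing on $Z$. The next lemma is proved in Section \ref{aux}.

\begin{lemma}\label{hilb}
Put $c_1=1/(4^NN!)$.
\begin{enumerate}
\item If $1\leq a\leq b$ and $\Bs_Z(b)$ has dimension at least $s$ at each point of $Z$, then $\hf_Z(b)\geq c_1(b/a)^s\hf_Z(a)$.
\item If the points of $Z$ are isolated in $\Bs_Z(b)$, then $\hf_Z(N(b-1))=\#Z$.
\item If $Z\subset X_F$ with $F$ generic, $1\leq i\leq r$, and $\Bs_Z(a)$ has dimension at most $r-i$ at each point of $Z$, then $\hf_Z(d_i)\leq N\hf_Z(a)$.
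\end{enumerate}
\end{lemma}

For the second step, let $W\subset\PP^N$ be reduced, closed, of pure dimension $r$ and defined over $K$. A point of $W\cdot X_F$ is \emph{simple} if it has multiplicity one. Put $\kappa(\mu)=((r+1)\mu)^r\deg W$.

\begin{lemma}\label{excess}
Let $F\in V$ have defect at most $\mu$ over $K$, where $1\leq\mu\leq d_1$.
\begin{enumerate}
\item $W\cap X_F$ is finite.
\item The points defined over $K$ have total multiplicity at most $\mu^r\deg W$ in $W\cdot X_F$.
\item If $d_1>(r+1)\mu$, the nonsimple points have total multiplicity at most $\kappa(\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, some $F_i$ vanishes on a positive-dimensional component of $W\cap\{F_1=\cdots=F_{i-1}=0\}$. This imposes at least $d_i+1>\mu$ conditions.

For (2), choose a linear form $y_0$ over $K$ vanishing at none of the points in question. The cone over the locus of $F$ has codimension at most $\mu$ and contains $0$. So it meets the linear space of tuples $(y_0^{d_i-\mu}Q_i)_i$ in codimension at most $\mu$. By (1), it contains such a tuple with $W\cap X_Q$ finite. For this tuple, the local multiplicities at our points add up to at most $\mu^r\deg W$ by B\'ezout's theorem. Upper semicontinuity gives the same bound for $F$.

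For (3), forms of degree at least $2\mu+1$ have independent first-order jets at any $\mu+1$ points. A singular point of $W$ has at most $r-1$ parameters, and lying on $X_F$ imposes $r$ conditions. A smooth point has $r$ parameters, and a nontransverse intersection there imposes $r+1$ conditions. So there are at most $\mu$ nonsimple points. Adjoining them to $K$ raises the defect of $F$ to at most $(r+1)\mu$. Now apply (2).
\end{proof}

\begin{proposition}\label{swap}
Let $F$ have defect at most $\mu\geq1$ over $K$, let $z$ be a relation on $X_F$ supported on $W$, and let $W_0$ be a component of $W$. If $d_1$ is large in terms of $N,\mu,\deg W$, then one of the sets $W_0\cap|z|$ and $(W_0\cap X_F)\setminus|z|$ has size bounded in terms of $N,\mu,\deg W$.
\end{proposition}
\begin{proof}
We will exchange some points of the two sets and obtain a second relation that differs from the first in too few points.

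Put $M=\kappa(2r\mu)+1$, and suppose that both sets have at least $M+\mu+\kappa(\mu)$ elements. Choose $M+\mu$ simple points from each. They impose independent conditions on every $F_i$, so their tuple has defect at most $\mu$ in $W_0^{2(M+\mu)}$. Hence at most $\mu$ of them fail to be generic in $W_0$ over $K$ and their predecessors. Discarding these, we can write
\[
W\cdot X_F=\sum_{i=1}^{D\deg W}x_i,\qquad z=\sum_in_ix_i,
\]
where $(x_1,\ldots,x_{2M})$ is generic in $W_0^{2M}$ over $K$, and $n_i\neq0=n_{M+i}$ for $1\leq i\leq M$.

Blow up the diagonal in the square of the smooth locus of $W_0$. A point of the blowup gives an ordered pair of points and a subscheme of length two. In the $M$-th power of the blowup, let $T$ be the open set where the $M$ subschemes are disjoint. The tuples in $V$ vanishing on these subschemes form a vector bundle $I\to T$, which is smooth of dimension $\dim V$. Reversing all $M$ pairs defines an involution $\sigma$ of $I$ over $V$.

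The pairs $(x_i,x_{M+i})$ give a generic point $\theta\in T$. Let $\mathcal P\subset I\times W^{D\deg W}$ be the locus over $K$ of $(\tau F,\theta,(x_i))$, where $\tau$ is a new transcendental. Then $\dim\mathcal P\geq\dim V-\mu$. By specialization, at every point of $\mathcal P$ the cycle $\sum n_ix_i$ is a relation, and $\sum x_i$ is the intersection cycle with $W$ provided the intersection is finite.

The image of $\mathcal P$ in $I$ is closed, is stable under scaling and dominates $T$, so it surjects onto $T$. It has dimension at least $\dim V-\mu$. Choose $\theta^0\in T(K)$ on all $M$ exceptional divisors; it is fixed by $\sigma$. Over it there is a point $\xi^0=(F^0,\theta^0,(x_i^0))\in\mathcal P$ such that $F^0$ has defect at most $\mu+2Mr$.

Since $I$ is smooth, every component of
\[
\{(\xi',\xi'')\in\mathcal P\times\mathcal P:\text{ the images of $\xi',\xi''$ in $I$ are exchanged by }\sigma\}
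\]
has dimension at least $2\dim\mathcal P-\dim I\geq\dim V-2\mu$. Let $(\xi',\xi'')$ be a generic point of a component through $(\xi^0,\xi^0)$. Write $\xi'=(F',\theta',(x_i'))$ and $\xi''=(F',\sigma\theta',(x_i''))$.

The set $W\cap X_{F'}$ is finite, because $W\cap X_{F^0}$ is. So the $x_i'$ and $x_i''$ are algebraic over $K(F')$, and $(F',\theta')$ has defect at most $2\mu$ in $I$. Hence $\theta'$ lies on at most $2\mu$ of the exceptional divisors, and has transcendence degree at most $2\mu(r-1)$ over $K(F')$. It follows that $F'$ has defect at most $2r\mu$.

Consider the relation $w=\sum n_i(x_i'-x_i'')$ on $X_{F'}$. Each $x_i''$ equals some $x_j'$, and then $x_i^0=x_j^0$ by specialization. If $x_i^0$ is simple, this forces $j=i$. So $|w|$ has at most $2\kappa(\mu+2Mr)$ points.

On the other hand, $M>\kappa(2r\mu)$, so $x_i'$ is simple in $W\cdot X_{F'}$ for some $i\leq M$. As $x_i'=x''_{M+i}$, its coefficient in $w$ is $n_i-n_{M+i}\neq0$. The pair $(F',x_i')$ has defect at most $2r\mu+n$. For large $d_1$ this contradicts Corollary \ref{additive}(1).
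\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Here ``bounded'' means bounded in terms of $N$. Every pair $(F,x)$ has defect at most $n$, so $e\geq m-n+2$ is large. Let $Z=Z_t\cup Z_{t'}$. By Lemma \ref{pencil}(1), $\Bs_Z(a)$ has the same dimension $s(a)$ at all points of $Z$.

By Theorem \ref{cb}, $Z$ fails to impose independent conditions in degree $d_r-2N$. So Lemma \ref{hilb}(2) gives $s(b)\geq1$ for $b\leq d_r/2N$. Suppose $s(a)\leq r-i$ and $1\leq a\leq b=\lfloor d_i/2N\rfloor$. Then parts (1) and (3) of that lemma give
\[
c_1(b/a)\hf_Z(a)\leq\hf_Z(b)\leq\hf_Z(d_i)\leq N\hf_Z(a).
\]
Hence there is an $\eta>0$, depending only on $N$, such that $b_i=\lfloor\eta d_i\rfloor$ satisfies $s(b_i)\geq r-i+1$ for every $i$.

For $1\leq a\leq b_1$, apply Lemma \ref{hilb}(1) along the chain $a\leq b_1\leq\cdots\leq b_r$. We get
\[
2D\geq\hf_Z(b_r)\geq c_1^r\,\frac{b_1\cdots b_r}{a^r}\,\hf_Z(a)\geq c_1^{r+1}\,b_1\cdots b_r\,a^{s(a)-r}.
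\]
So $s(a_0)\leq r$ for some bounded $a_0$.

The dimension of $\Bs_{Z_t}(a_0)$ is the same at all points of $Z_t$, and is at most $r$. It equals $r$ by Lemma \ref{hilb}(3), because $\hf_{Z_t}(d_1)\geq\min(e,d_1+1)$ is large. Let $W_t$ be the union of the $r$-dimensional components that meet $Z_t$. It contains $Z_t$ and has degree at most $a_0^N$. The base locus is determined by at most $\binom{a_0+N}N$ of the points. So $W=W_t\cup W_{t'}$ is defined over a field $K$ of bounded transcendence degree, and $F$ has bounded defect over $K$. By Lemma \ref{excess}, $W\cap X$ is finite. Thus $W_t$ does not contain $C$, and so it misses $Z_{t'}$.

Some component $W_0$ of $W_t$ contains at least $e/a_0^N$ points of $Z_t$. By Proposition \ref{swap} applied to $Z_t-Z_{t'}$, all but boundedly many points of $W_0\cap X$ lie in $Z_t$. By Lemma \ref{excess}(3), the number $D\deg W_0-\#(W_0\cap Z_t)$ is bounded. As $e\leq D$, it follows that $W_0$ is an $r$-plane $\Lambda_t$ and that $D-e$ is bounded.

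A conjugate of $\Lambda_t$ over $L(t)$ is a component of $W_t$, and it too contains all but boundedly many points of $Z_t$. If it differed from $\Lambda_t$, then $W\cdot X$ would have too many nonsimple points. So $\Lambda_t$ is stable, and it contains the whole orbit $Z_t$. The cycle $R=\Lambda_t\cdot X-Z_t$ is effective, stable and of bounded degree. A point of $R$ not defined over $L$ would give a nonzero relation of bounded support by Lemma \ref{pencil}(4). Corollary \ref{additive}(1) excludes this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
By Lemma \ref{excess}(1), every $r$-plane meets $X$ in a finite set. This gives a converse to Theorem \ref{structure}.
\begin{quote}
$(*)$ Let $\Lambda_\tau$, $\tau\in\PP^1$, be a family of $r$-planes with $\Lambda_\tau\cdot X\geq R$ for general $\tau$, where $R$ is a fixed effective cycle. If $x\in X$ lies on some but not all $\Lambda_\tau$, then $x$ lies on a curve in $X$ of gonality at most $D-\deg R$.
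\end{quote}
Indeed, $\{(y,\tau):y\in\Lambda_\tau\cap X\}$ is finite and flat of degree $D$ over $\PP^1$, and its cycle contains $R\times\PP^1$. A component through a point $(x,\tau)$ has degree at most $D-\deg R$, and it is not contracted in $X$.

Given a curve of gonality $e\leq D$, write $R=\sum_{j=1}^s\mu_jo_j$ for the cycle of Theorem \ref{structure}, and put $\gamma=\deg R=D-e$. The points $o_j$ lie in $\Lambda_t\cap\Lambda_{t'}$, and $\Lambda_{t'}$ misses $Z_t$. So they lie in an $(r-1)$-plane $A\subset\Lambda_t$. Since $\gamma$ is bounded, the finite schemes below impose independent conditions in the degrees $d_i$.

\smallskip
(1) The $o_j$ impose $rs$ conditions on $F$, and they have transcendence degree at most $r(n+1)+(r-1)s$. So $s\leq r(n+1)$. Thus $\Lambda_t$, $A$ and the $o_j$ are defined over a field of transcendence degree at most $r^2(n+1)+n\leq N^3$. Lemma \ref{excess}(2) gives $\gamma\leq N^{3r}$.

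\smallskip
(2) Consider the variety of tuples consisting of $F\in V$, an $(r-1)$-plane $A$, and $r(n+1)$ distinct points of $A\cap X_F$. It is irreducible of dimension $\dim V$. We show that it dominates $V$.

Take affine coordinates $(u_1,\ldots,u_{r-1},w_0,\ldots,w_n)$ and $A=\{w=0\}$. Choose $n+1$ disjoint sets $S_0,\ldots,S_n$ of $r$ points, each spanning $A$. Choose $F$ vanishing on them, with differential $(du_1,\ldots,du_{r-1},dw_\alpha)$ at each point of $S_\alpha$. A first-order deformation of $A$ has the form $w_\alpha=\varphi_\alpha(u)$ with $\varphi_\alpha$ affine linear. If the points stay on $X_F$, their $u$-coordinates do not move and $\varphi_\alpha$ vanishes on $S_\alpha$. So the deformation is trivial. The map to $V$ is unramified at this point, hence dominant. Applying $(*)$ to a pencil of $r$-planes containing $A$ gives $\cvg(X)\leq D-r(n+1)$.

Now let $\min(n,r)\leq2$, let $C$ compute $\cvg(X)$, and take $x\in Z_t$. Let $\Sigma$ be the part of the scheme $\Lambda_t\cap X$ supported on the $o_j$. At $o_j$ it has length $\mu_j$ and, as $X$ is smooth, embedding dimension at most two.

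Such subschemes of $\Aff^r$ supported at a fixed point have at most $(r-1)(\mu_j-1)$ parameters. To see this, project isomorphically into a coordinate plane. The punctual Hilbert scheme of the plane has dimension $\mu_j-1$ in every characteristic \cite{Pre}, and each of the other $r-2$ coordinates is an element of the maximal ideal, which has dimension $\mu_j-1$.

Choosing $\Lambda_t\ni x$, then $A\subset\Lambda_t$, then the $o_j\in A$ and finally $\Sigma$, we find that $\Sigma$ has transcendence degree at most $rn+r+(r-1)\gamma$ over $\FF(x)$. It imposes $r\gamma$ conditions on the tuples vanishing at $x$, and $F$ is a generic such tuple. So $\gamma\leq r(n+1)$.

\smallskip
(3) By (1), it suffices to show that $D-\cvg(X)$ does not decrease when $\mathbf d=(d_i)$ is replaced by $\mathbf d'=(d_i')$ with all $d_i'\geq d_i$. Let $C$ compute $\cvg(X)$, take $x\in Z_t$, and work in an affine chart over $\FF$ containing $x$ and the $o_j$.

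Let $J$ parametrize distinct points $x,o_1,\ldots,o_s$ together with an $r$-tuple of $\gamma$-jets at each $o_j$. Let $S\subset J$ be the locus of our points with the jets of $F$. The tuples $(F,x,o_1,\ldots,o_s)$ of multidegree $\mathbf d$ with $F(x)=0$ form an affine bundle over $J$. The preimage $S_{\mathbf d}$ of $S$ is irreducible of dimension $\dim\XX_{\mathbf d}+\delta$, where $\delta=sN-\codim S$ does not depend on $\mathbf d$.

The fiber of $S_{\mathbf d}\to\XX_{\mathbf d}$ over our generic pair $(F,x)$ is nonempty, so it has dimension $\delta$. Regarding the $F_i$ as polynomials of degree at most $d_i'$, we see that it is also a fiber of $S_{\mathbf d'}\to\XX_{\mathbf d'}$. The latter map is therefore dominant. So there is an $F'$ of multidegree $\mathbf d'$, with $(F',x)$ generic, that has the same $\gamma$-jets as $F$ at the $o_j$.

The plane $\Lambda_t$ is defined over a purely inseparable extension of $L(t)$, so it is the generic member of a family over $\PP^1_L$. A local intersection multiplicity of at least $\mu_j\leq\gamma$ is detected by $\gamma$-jets. Hence $\Lambda_\tau\cdot X_{F'}\geq R$ for general $\tau$. Since $x\in\Lambda_t\setminus\Lambda_{t'}$, statement $(*)$ gives $\cvg(X_{F'})\leq d_1'\cdots d_r'-\gamma$.
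\end{proof}

\begin{remark}
The equality in Theorem \ref{ci}(2) does not extend to all $n$ and $r$. If $n\geq r-1$, let $A$ be an $(r-1)$-plane tangent to $X$ at a point. Every $r$-plane containing $A$ meets $X$ there with multiplicity at least $2^{r-1}$. So $(*)$ gives $\gamma(n,r,p)\geq2^{r-1}$, which exceeds $r(n+1)$ for $(n,r)=(6,7)$.
\end{remark}

\section{Linear sections and Hilbert functions}\label{aux}
It remains to prove Lemmas \ref{ext}, \ref{plane} and \ref{hilb}. The rank one argument in the first proof follows an idea of Voisin \cite{Voi}.

\begin{proof}[Proof of Lemma \ref{ext}]
(1) Scaling the variables shows that $0\in B$. Fix $g\in P_{N+c}$. The linear maps $\iota:k^N\to k^{N+c}$ with $g\circ\iota\in B$ form a closed set containing $0$, so of codimension at most $c$. The noninjective maps have codimension $c+1$. So some such $\iota$ is injective.

(2) Write $I_\Lambda$ for the space of tuples vanishing on a linear subspace $\Lambda$. It is spanned by the products $lu$, where $l$ is a linear form vanishing on $\Lambda$ and $u$ is a tuple of polynomials whose degree bounds are lowered by one. Hence $\sum_\alpha I_{\Lambda_\alpha}=I_{\bigcap\Lambda_\alpha}$.

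Let $\mathcal J$ be the variety of pairs $(g,\Lambda)$, with $g\in P_{N+1}$ and $\Lambda$ a hyperplane such that $g|_\Lambda\in B$. It is irreducible of codimension $c$, so the fibers of $\mathcal J\to B^{(1)}$ have dimension at least $N-1$. Let $g$ be a smooth point of $B^{(1)}$. For each $\Lambda$ in its fiber, $g+I_\Lambda\subset B^{(1)}$, and so $I_\Lambda\subset T_gB^{(1)}\neq P_{N+1}$. These hyperplanes therefore have nonzero intersection. By dimension, the fiber consists of all hyperplanes containing one line $\lambda(g)$.

Let $f\in B$ be general, and let $g(y,w)=f(y)+wu(y)+w^2(\cdots)$ be a general extension. If $l(y)$ vanishes on $\lambda(g)$, then $g(y,\tau l(y))\in B$ for all $\tau$, so $lu\in T_fB$. Thus the linear map
\[
(k^N)^*\to P_N/T_fB,\qquad l\mapsto lu,
\]
has rank at most one for general $u$, and hence for all $u$. In a linear space of maps of rank at most one, the nonzero maps have the same kernel or the same image. Here the images span a space of dimension $c\geq2$, so the kernels agree. Therefore $\lambda(g)$ is a line $\lambda(f)$ depending only on $f$. It is the unique line $\lambda$ with $I_\lambda\subset T_fB$.

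Let $J\subset B\times\PP^{N-1}$ be the closure of the set of pairs $(f,\lambda(f))$ with $f$ general. It is irreducible and $\GL_N$-stable, and $\dim J=\dim B$. We have shown that $(g|_\Lambda,\lambda(g))\in J$ for general $(g,\Lambda)\in\mathcal J$. By closedness this holds whenever $g$ is a smooth point. So
\[
\bigl(g(y,l(y)),\lambda\bigr)\in J
\]
for general $(f,\lambda)\in J$, a general extension $g$ of $f$, and any $l$ vanishing on $\lambda$. These data range over an irreducible variety, so the inclusion holds for all of them. Taking $g=f+wu$ shows that the fiber $J_\lambda$ is stable under translation by each $lu$, hence by $I_\lambda$. Thus $J_\lambda$ is the preimage of a closed set $B_1\subset P_1$ under restriction to $\lambda$. By homogeneity, $B_1$ is $\GL_1$-stable, does not depend on $\lambda$, and has codimension $c+N-1$. Since $J\to B$ is surjective, this proves (2).
\end{proof}

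\begin{proof}[Proof of Lemma \ref{plane}]
Let $I$ be the ideal of $\Gamma$, and let $\bar I$ be its restriction to a general line. Put
\[
\Delta_i=\hf_\Gamma(i)-\hf_\Gamma(i-1)=i+1-\dim\bar I_i .
\]
Then $\sum_i\Delta_i=\#\Gamma$, $\Delta_i=i+1$ for $i<\delta$, and $\Delta_{m+1}\geq1$. By descending induction, it suffices to show that if $\delta\leq i\leq m$ and $\Delta_i\leq\Delta_{i+1}$, then $\Delta_i\geq\delta$.

In this case $U=\bar I_i$ is nonzero, and its products with linear forms span a space of dimension at most $\dim U+1$. The kernel of $U\otimes\OO_{\PP^1}\to\OO(i)$ is a sum of $\dim U-1$ negative line bundles, so each of them must be $\OO(-1)$. Hence $U$ consists of all multiples of one form, of degree $\Delta_i$. As the line is general, this form is the restriction of the greatest common divisor $Q$ of $I_i$.

The ideal of $\Gamma'=\Gamma\setminus\{Q=0\}$ contains $I_i/Q$, which restricts onto all binary forms of degree $i-\Delta_i$. So $\Gamma'$ imposes independent conditions in this degree. If $\Gamma'$ were nonempty, multiplying by $Q$ would give a form of degree $i\leq m$ vanishing at all but exactly one point of $\Gamma$. This contradicts minimality. So $Q$ vanishes on $\Gamma$, and $\Delta_i\geq\delta$.
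\end{proof}

\begin{proof}[Proof of Lemma \ref{hilb}]
Work in an affine chart containing $Z$. Choose $S_0\subset Z$ of size $\hf_Z(a)$ imposing independent conditions in degree $a$.

(1) For $x\in S_0$, let $Q_x$ of degree at most $a$ be nonzero at $x$ and zero on the rest of $S_0$. Put $j=\lfloor(b+1)/(a+1)\rfloor\geq b/4a$ and $Y=\Bs_Z(b)$, with its reduced structure. The products of the $Q_x^j$ with polynomials of degree less than $j$ have degree at most $b$, and they span $\prod_{x\in S_0}\OO_{Y,x}/\mathfrak m_x^j$. Each factor has length at least $\binom{j-1+s}s\geq j^s/s!$. Since $Y$ and $Z$ impose the same conditions in degree $b$, the inequality follows.

(2) We use the B\'ezoutian, as in \cite{SS}. Choose $Q_1,\ldots,Q_N$ of degree at most $b$ having the points of $Z$ as isolated common zeros. Let $A$ be the product of the local rings of $k[y]/(Q_1,\ldots,Q_N)$ at these points. Write $Q_i(y)-Q_i(y')=\sum_jQ_{ij}(y,y')(y_j-y_j')$ with $\deg Q_{ij}\leq b-1$, and put $\Theta=\det(Q_{ij})\in A\otimes A$.

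By Cramer's rule $(y_j-y_j')\Theta=0$, so the map $A^*\to A$, $\varphi\mapsto(1\otimes\varphi)\Theta$, is $A$-linear. It takes evaluation at $x\in Z$ to $\Theta(y,x)$, which generates the socle of the local complete intersection $A_x$ \cite[\S2.3]{BH}. Every nonzero submodule of $A^*$ contains one of these evaluations. So the map is injective, hence bijective. Thus $A$ is spanned by polynomials of degree at most $N(b-1)$.

(3) The set $\Bs_Z(a)$ is defined over $\FF(S_0)$, so each point of $Z$ has transcendence degree at most $r-i$ over this field. Choose $S\subset Z$ of size $\hf_Z(d_i)$ imposing independent conditions in degree $d_i$. It imposes independent conditions on each of $F_i,\ldots,F_r$. Since $F$ is generic,
\[
(r-i+1)\,\#S\leq\trdeg_\FF\FF(S)\leq N\,\#S_0+(r-i)\,\#S .\qedhere
\]
\end{proof}

\end{document}
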